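\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\sss}{\mathbb{S}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mat}{\operatorname{Mat}}

\numberwithin{equation}{section}
\newenvironment{Plain}{\refstepcounter{equation}\par\vspace{0.35cm}
\noindent{\bf (\theequation)}\ }{\par\vspace{0.35cm}}
\newenvironment{Thm}{\begin{Plain}{\sc Theorem: }\it}{\end{Plain}}
\newenvironment{Prop}{\begin{Plain}{\sc Proposition: }\it}{\end{Plain}}
\newenvironment{Lem}{\begin{Plain}{\sc Lemma: }\it}{\end{Plain}}
\newenvironment{Pf}[1][]{\par\noindent{\sc Proof#1:} }{\quad$\blacksquare$\par\vspace{0.4cm}}

\title{Holomorphic Lefschetz fibrations and finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

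\begin{abstract}
\noindent We prove that a Lefschetz fibration of genus at least two over the Riemann sphere is holomorphic if and only if, in every finite cover of its smooth part, the first cohomology of the fibres underlies a polarised variation of Hodge structure of weight one. Linear representations of the monodromy therefore give a complete set of obstructions to a rational symplectic form on a four-manifold being K\"ahler. The proof passes to the universal cover of the fibre, where the Schottky problem for families turns out to be vacuous.
\end{abstract}

\section{Introduction}

We begin by setting two facts side by side. (i) A Lefschetz fibration is determined by a homomorphism from a free group to a mapping class group. For a given genus and given critical values, the theorem of Arakelov and Parshin \cite{Ar} says that finitely many of these homomorphisms come from complex surfaces, but does not say which. (ii) The cohomology of each finite cover of the fibre turns the homomorphism into a local system, and for a complex surface all of these local systems are variations of Hodge structure. We shall show that the property in (ii) picks out exactly the finite set in (i).

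The idea of separating K\"ahler from symplectic pencils by linearising the monodromy is due to Smith \cite{Sm}. He used conformal blocks, obtained a necessary condition of Brill-Noether type, and drew attention to the problem of characterising the holomorphic monodromies. We keep only the abelian part of his picture, but apply it to every cover. \medskip

Our Lefschetz fibrations $f:X\to\sss^2$ have genus $g\geq2$, at least one singular fibre, one node in each singular fibre, and no spherical fibre components. Fix a complex structure $j$ on $\sss^2$. We say $f$ is \emph{holomorphic over $j$} if there is a holomorphic Lefschetz fibration over $(\sss^2,j)$ with the same critical values and the same monodromy; the two fibrations are then isomorphic \cite{GS}. Let $B$ be the Riemann surface of regular values and $X^\circ=f^{-1}(B)$. A finite connected cover of $X^\circ$ is a bundle, with connected fibre $\Sigma'$, over a finite cover $B'$ of $B$. Call the cover \emph{Hodge} if the local system $H^1(\Sigma';\zz)$ on $B'$ underlies a variation of Hodge structure of type $\{(1,0),(0,1)\}$ polarised by the cup product. Equivalently, its homological monodromy is that of a holomorphic family of principally polarised abelian varieties over $B'$.

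\begin{Thm}

(A) A Lefschetz fibration $f:X\to\sss^2$ is holomorphic over $j$ if and only if every finite cover of $X^\circ$ is Hodge. It is enough to test one sequence of Galois covers whose fibre groups decrease to the trivial group.

(B) A symplectic form with rational cohomology class on a closed four-manifold is K\"ahler if and only if it has a compatible Lefschetz pencil whose blow-up satisfies the condition in (A) for some $j$.

(C) A smooth bundle of closed surfaces of genus $g\geq 2$ over a Riemann surface of finite type, with non-elementary monodromy, is isomorphic to a holomorphic family if and only if the $L^2$-cohomology of the universal covers of its fibres carries a polarised variation of Hodge structure of weight one, invariant under the deck group.
\end{Thm}

\noindent The terms in (B) and (C) are made precise in Section 6 and in (\ref{schottky}). One Hodge cover yields a family of abelian varieties which have no evident reason to be Jacobians, and in (A) we assume no compatibility or uniform bound between the families given by different covers. The conclusion is that whenever $f$ fails to be holomorphic over $j$, classical Hodge theory detects the failure on some finite cover.

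Many necessary conditions for holomorphicity are known, and they have been used to construct non-holomorphic fibrations, see \cite{OS,Mo}. Banerjee and Salter \cite{BS} have found the monodromy \emph{groups} of sufficiently ample pencils on simply connected surfaces. The main sufficient condition is the theorem of Siebert and Tian \cite{ST} for genus two fibrations with irreducible fibres and transitive monodromy. We know of no earlier criterion in terms of linear representations which is both necessary and sufficient. Result (A) is also an anabelian statement about the moduli space of curves; Hodge-theoretic statements of this kind are proposed by Xu \cite{Xu} for sections of families of curves, and proved by Wang \cite{Wa} for curves and ball quotients, which have uniformising variations of Hodge structure. What the homology of finite covers sees of a single mapping class is studied in \cite{Ko,McM}. \medskip

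Section 2 collects the results we quote. In Section 3 we prove (C). The universal Schottky locus is defined by polynomial equations, and we show that a period map satisfies them at infinity, hence everywhere. The use of degenerate Kleinian groups as boundary values goes back to Imayoshi and Shiga \cite{IS}. To deduce (A) we take a limit of the Hodge structures of the covers. That limit might degenerate along an isotropic subspace, and most of our work consists in ruling this out. Section 4 gives the topological input, Section 5 the linear algebra, and Section 6 completes the proofs.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}

Let $X^\circ\to B$ be a smooth oriented bundle with closed fibre $\Sigma$ of genus $g\geq2$ over a Riemann surface of finite type. We always assume that the monodromy group is \emph{non-elementary}, meaning that it contains two independent pseudo-Anosov classes. Then $B=\dd/\pi_1(B)$ is hyperbolic of finite area. Put $\Gamma=\pi_1(\Sigma)$ and $G=\pi_1(X^\circ)$, so that
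$$1\to\Gamma\to G\to\pi_1(B)\to1.$$
The group $G$ acts on $\Gamma$ by conjugation, on the disc $\dd$, and on the Teichm\"uller space $T_g$. A holomorphic family over $B$ with the given monodromy amounts to a $G$-equivariant holomorphic map $\dd\to T_g$.

\begin{Plain}\label{lefschetz}
A Lefschetz fibration over $\sss^2$ has two special properties. (i) Its monodromy group preserves no multicurve \cite{Sm2}. Since it contains a Dehn twist, it is non-elementary \cite{Iv}. (ii) The square of the relative canonical class, $\kappa(f)=c_1^2(X)+8(g-1)$, is at least $4g-4$ \cite{St}. In particular $\kappa(f)\neq0$.
\end{Plain}

Next we recall the universal period map of Kirillov, Yuriev, Nag and Sullivan \cite{NS,TT}. Fix $y_0\in T_g$, and so an action of $\Gamma$ on the unit disc $\Delta$ and on its exterior $\Delta^*$. Let $H$ be the space of boundary values of complex functions of finite Dirichlet integral on $\Delta$, modulo constants. It is also the space of $L^2$ harmonic one-forms on $\Delta$, and the reduced first $\ell^2$-cohomology of a lifted triangulation \cite{Do}. It carries the Hermitian form
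$$[u,v]=\frac{i}{2\pi}\int_\Delta du\wedge d\bar v .$$
We have $H=H^+\oplus H^-$, with orthonormal bases $e_m=z^m/\sqrt m$ and $z^{-m}/\sqrt m$ $(m\geq1)$, and the form is given by the operator $J=\pm1$ on $H^\pm$. The group $G$ acts on the circle through the lifts of the monodromy diffeomorphisms. It acts on $H$ by bounded operators preserving the form.

A univalent function $w(z)=z+\sum_{n\geq1}a_nz^{-n}$ on $\Delta^*$ has Grunsky coefficients defined by
\begin{equation}\label{grunsky}
\log\frac{w(z)-w(\zeta)}{z-\zeta}=-\sum_{m,n\geq1}c_{mn}z^{-m}\zeta^{-n}.
\end{equation}
Each $c_{mn}$ is a universal polynomial in the $a_k=c_{1k}$, and the Schwarzian derivative of $w$ is $-6\sum mn\,c_{mn}z^{-m-n-2}$. The matrix $(\sqrt{mn}\,c_{mn})$ defines a contraction $W:H^+\to H^-$. If $F_m$ is the $m$-th Faber polynomial of $w$, the area theorem \cite[\S3.1]{Po} states that
\begin{equation}\label{area}
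1-\|We_m\|^2=\frac1{\pi m}\int_{\cc\setminus w(\Delta^*)}|F_m'|^2 .
\end{equation}
Here $F_1'=1$, and for each $m$ the integrand is bounded independently of $w$.

A point $y\in T_g$ is given by a Beltrami differential on $\Delta$, and solving the Beltrami equation gives such a function $w$. Its Schwarzian defines the Bers embedding of $T_g$ in the finite-dimensional space $Q$ of $\Gamma$-invariant holomorphic quadratic differentials on $\Delta^*$. The graph of its Grunsky operator $W(y)$ consists of the boundary values of the $y$-holomorphic functions of finite Dirichlet integral. The map $y\mapsto W(y)$ is holomorphic and injective, $\|W(y)\|<1$, $W(y_0)=0$, and $\alpha\in G$ carries the graph of $W(y)$ to that of $W(\alpha y)$.

\begin{Plain}\label{kleinian}
We use three facts about Kleinian groups and random walks. \medskip

(i) If $w$ is univalent with Schwarzian in $Q$, then $w\Gamma w^{-1}$ is a Kleinian group isomorphic to $\Gamma$. If it has no parabolics, then either the Schwarzian lies in $T_g$, or the group is \emph{totally degenerate}: $w(\Delta^*)$ is its whole domain of discontinuity \cite{Ma}. In the latter case $\cc\setminus w(\Delta^*)$ has area zero, by work of Thurston and Bonahon \cite{Bo,Ca}. \medskip

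(ii) Let $(\alpha_k)$ be the random walk on $\pi_1(B)$ defined by a probability measure of full support. Almost surely the shortest curves of $\alpha_ky_0$ converge to a point in the boundary of the curve complex \cite[Theorem 1.1]{MT}. That filling lamination is then an end invariant of every accumulation point of $\alpha_ky_0$ in $Q$ \cite[Theorem 1.1]{BBCM}. So every accumulation point is totally degenerate and has no parabolics. \medskip

(iii) For each $b\in\dd$ there is a probability measure $\nu_b$ of full support on $\pi_1(B)$ such that $F(b)=\sum\nu_b(\alpha)F(\alpha b)$ for all bounded harmonic functions $F$ on $\dd$ \cite{Fu,LS}. By iteration, $F(b)$ is the mean of $F(\alpha_kb)$ for every $k$.
\end{Plain}

Lastly we need linear algebra over a von Neumann algebra $M$ with a faithful normal tracial state, see \cite{Lu,FK}. We extend the trace to matrices by summing over the diagonal, and write $\UU M$ for the algebra of affiliated operators. By a \emph{module}, or a submodule, we always mean a right module $p(\UU M)^n$, where $p\in\Mat_n(M)$ is a projection; its dimension is $\tr p$. Kernels, images, finite sums and intersections are again modules, dimension is additive, and injective endomorphisms are invertible. A \emph{form} on a module is a Hermitian endomorphism $h$, regarded as the pairing $u^*hv$. A \emph{metric} is a positive invertible form.

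A sequence $x_k$ tends to zero \emph{in measure} if $\tr 1_{(\epsilon,\infty)}(|x_k|)\to0$ for all $\epsilon>0$. This topology is complete. Sums, products, adjoints, inverses and positive square roots are continuous for it. On norm-bounded sets it agrees with the strong topology and with that of $\|x\|_2=(\tr x^*x)^{1/2}$. For bounded operators with bounded inverses, $\tr\log|xy|=\tr\log|x|+\tr\log|y|$.

Let $V=V^+\oplus V^-$ have the form $J=\pm1$. For $W:V^+\to V^-$ put $\hat W=W+W^*$. If $W$ is a contraction and $1-\hat W^2$ is injective, then $m_W=(1+\hat W)(1-\hat W^2)^{-1/2}$ preserves $J$. It carries the graph of a contraction $Z$ to the graph of the contraction
\begin{equation}\label{moebius}
m_W(Z)=W+(1-WW^*)^{1/2}\,Z(1+W^*Z)^{-1}(1-W^*W)^{1/2}.
\end{equation}
The \emph{Hodge metric} of $W$, which is $J$ on the graph of $W$ and $-J$ on its $J$-orthogonal complement, is
\begin{equation}\label{hodgemetric}
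m_W^{-2}=(1-\hat W)(1+\hat W)^{-1}.
\end{equation}

Let $N$ be the von Neumann algebra of $\Gamma$, which is a factor, and put $d=g-1$. Each of $H^\pm$ has $\Gamma$-dimension $d$, so we identify it with $(L^2N)^d$. Then $W(y)\in\Mat_d(N)$. An element $\alpha\in G$ acts on $H$ by $v\mapsto A_\alpha\,\alpha(v)$, where the automorphism $\alpha$ of $N$ is applied to each entry, and $A_\alpha\in GL_{2d}(N)$ preserves $J$.

A \emph{coefficient algebra} is a tracial von Neumann algebra $M\supset N$ with a trace-preserving action of $G$ extending that on $N$. A \emph{$G$-module} over $M$ is a module with a $G$-action satisfying $\alpha(vx)=\alpha(v)\alpha(x)$. The matrices $A_\alpha$ make $H_M=(\UU M)^{2d}$ a $G$-module with invariant form $J$. The $G$-submodules of $H_N$ correspond to the closed $G$-invariant subspaces of $H$. A \emph{period map over $M$} is a holomorphic map $b\mapsto Z_b$ from $\dd$ to the \emph{closed} unit ball of $\Mat_d(M)$ whose graphs $E_b\subset H_M$ satisfy $\alpha E_b=E_{\alpha b}$. It is \emph{non-degenerate} if every $1-Z_b^*Z_b$ is injective.

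%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Schottky}

We first show that the universal period matrix becomes unitary along a typical path to infinity.

\begin{Prop}\label{unitary}
For almost every path $(\alpha_k)$ of a random walk as in (\ref{kleinian}), the operators $W_k=W(\alpha_ky_0)$ satisfy $\tr(1-W_k^*W_k)\to0$.
\end{Prop}

\begin{Pf}
The normalised univalent functions form a compact family, on which the omitted area $\pi(1-\sum n|a_n|^2)$ is upper semicontinuous. By (\ref{kleinian})(i) and (ii) this area vanishes at every accumulation point of the sequence $\alpha_ky_0$, so it tends to zero along the sequence. By (\ref{area}) the positive contractions $1-W_k^*W_k$ tend to zero on each $e_m$, and therefore strongly.
\end{Pf}

\noindent By a polarised variation of Hodge structure in Theorem (C) we mean a period map over $N$ with $\|Z_b\|<1$. A holomorphic family $\tau:\dd\to T_g$ provides one, namely $W\circ\tau$. The converse holds in a slightly stronger form, which we shall need.

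\begin{Thm}\label{schottky}
Every non-degenerate period map $Z$ over $N$ has the form $W\circ\tau$, for a $G$-equivariant holomorphic map $\tau:\dd\to T_g$.
\end{Thm}

\begin{Pf}
Fix $b\in\dd$ and take the random walk defined by $\nu_b$, lifting each $\alpha_k$ to $G$. We claim that almost surely
\begin{equation}\label{close}
Z_{\alpha_kb}-W_k\to0\quad\text{strongly.}
\end{equation}
The matrix $A_{\alpha_k}$ carries $H^+$ to the graph of $W_k$, so it is the product of $m_{W_k}$ and a block diagonal unitary. Hence $Z_{\alpha_kb}=m_{W_k}(Z'_k)$, where $|Z'_k|$ has the same distribution as $|Z_b|$. The operator $1+W_k^*Z_k'$ is bounded below by $\eta$ on the spectral submodule where $|Z_k'|\leq1-\eta$. The codimension of that submodule is independent of $k$, and tends to zero with $\eta$ because $Z$ is non-degenerate. So the operators $(1+W_k^*Z'_k)^{-1}$ are bounded in measure. By (\ref{moebius}) and (\ref{unitary}), the difference in (\ref{close}) tends to zero in measure. It is bounded in norm, and the claim follows.

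Let $P$ be a polynomial in finitely many matrix coefficients $\langle Z\xi,\xi'\rangle$, with $\xi\in H^+$ and $\xi'\in H^-$, and suppose that $P$ vanishes on $W(T_g)$. The function $P\circ Z$ is bounded and holomorphic on $\dd$, and $P(Z_{\alpha_kb})\to0$ almost surely. By (\ref{kleinian})(iii) and dominated convergence, $P(Z_b)=0$.

Write $Z_b=(\sqrt{mn}\,c_{mn})$ and $w_b(z)=z+\sum c_{1n}z^{-n}$. The polynomial relations among Grunsky coefficients hold on $W(T_g)$, hence for $Z_b$, so (\ref{grunsky}) holds for $w_b$ as an identity of formal series. Since $|c_{mn}|\leq1$, the series converge on $\Delta^*\times\Delta^*$. The difference quotient of $w_b$ is thus an exponential, and $w_b$ is univalent with Grunsky operator $Z_b$. The value of its Schwarzian $q_b$ at a point is a matrix coefficient of $Z_b$, so the equations expressing $\Gamma$-invariance pass to $q_b$ in the same way. We have obtained a holomorphic map $b\mapsto q_b\in Q$.

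For $1\neq\gamma\in\Gamma$, the squared trace of $w_b\gamma w_b^{-1}$ is a holomorphic function of $q_b$, and so of $b$. It omits $[0,4)$, because the group is discrete and torsion-free. If it takes the value $4$ it is therefore constant. By (\ref{close}), $\gamma$ would then be parabolic at the accumulation points of $\alpha_ky_0$, contrary to (\ref{kleinian})(ii). So $w_b\Gamma w_b^{-1}$ has no parabolics. It is not totally degenerate, since $\|Z_be_1\|<1$ and hence $w_b$ omits a set of positive area. By (\ref{kleinian})(i), $\tau(b)=q_b$ lies in $T_g$. Then $Z=W\circ\tau$, and $\tau$ is equivariant because $W$ is equivariant and injective.
\end{Pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Picard-Lefschetz}

From now on $X^\circ\to B$ is the smooth part of a Lefschetz fibration over $\sss^2$. The monodromy on $H^1(\Sigma)$ is often reducible, for instance when $b_1(X)>0$. On the universal cover it never is.

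\begin{Prop}\label{irreducible}
The only closed $G$-invariant subspaces of $H$ are $0$ and $H$.
\end{Prop}

\begin{Pf}
Let $a$ be a vanishing cycle. Its image $c$ under a high power of a pseudo-Anosov monodromy fills $\Sigma$ together with $a$. Take both curves to be geodesics. Every lift to $\Delta$ of the twist in $a$ or $c$ acts as an element of $G$. Fix a lift $\tilde c$, with endpoints $c^\pm$. We claim that each non-zero closed invariant subspace $S$ contains a function $u$ which is constant near $c^+$ and near $c^-$, with $u(c^+)\neq u(c^-)$.

Let $A$ be a thin collar of $a$ supporting the twist, triangulate $(\Sigma,A)$, and let $\tilde A\subset\Delta$ be the preimage of $A$. The reduced first $\ell^2$-cohomology of $(\Delta,\tilde A)$ is an orthogonal sum $\tilde H=\bigoplus H_R$ over the components $R$ of $\Delta\setminus\tilde A$. A strip has no reduced $\ell^2$-cohomology, so the natural map $\iota:\tilde H\to H$ has dense image \cite[Theorem 1.21]{Lu}. Counting $\Gamma$-dimensions, $\iota^{-1}(S)$ is strictly larger than $\ker\iota$.

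Let $t$ be the lift of the twist in $a$ which is the identity on a region $R$. It agrees with a deck transformation on each region, so it acts unitarily on $\tilde H$. No power $t^m$, $m\neq0$, is the identity on a second region. Indeed, on a neighbour of $R$ it is a non-trivial translation along the common strip, and so it moves all the other strips bounding that neighbour, together with the regions beyond them. A non-trivial deck transformation fixes no non-zero $\ell^2$ cochain. Hence the fixed space of $t$ is exactly $H_R$, and by the mean ergodic theorem the projection to $H_R$ preserves $\iota^{-1}(S)$. This holds for every $R$, so $S$ contains a non-zero element of some $\iota(H_R)$.

This element is represented by a function $u$ of finite Dirichlet integral which is constant on each component of $\Delta\setminus R$. The constants are not all equal. If they were, we could take them to be zero; since $R$ lies within bounded distance of its boundary, $u$ would be square-integrable and its class would vanish. The lifts of $c$ cut $R$ into compact polygons, so their arcs connect up all the boundary components of $R$. Some lift of $c$ therefore runs between two components of $\Delta\setminus R$ on which $u$ has different values. Translating by $\Gamma$ proves the claim. \medskip

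\noindent Now suppose $S\neq0,H$. Its orthogonal complement $S^\perp$ for $[\,,]$ is also invariant and non-zero. Choose $u\in S$ and $v\in S^\perp$ as in the claim. Let $t_1,t_2$ be the lifts of the twist in $c$ which fix the two regions adjacent to $\tilde c$, and let $L_1,L_2$ be the corresponding components of $\sss^1\setminus\{c^\pm\}$. Then $t_1=\gamma t_2$, where $\gamma$ generates the stabiliser of $\tilde c$ in $\Gamma$ and commutes with both. Put
$$\beta_k=\gamma^{-k}t_1^{2k}=\gamma^kt_2^{2k}.$$
The fixed points of $t_i$ in $L_i$ accumulate at both ends of $L_i$, so the $t_i$-orbit of a compact subset of $L_i$ is relatively compact in $L_i$. As $k\to\infty$, the map $\beta_k$ therefore pushes compact subsets of $L_1$ to one of $c^\pm$, and compact subsets of $L_2$ to the other. On the circle, $du$ is compactly supported in $L_1\cup L_2$. For large $k$ we obtain
$$[u,v\circ\beta_k]=\frac{1}{2\pi i}\oint\overline{v\circ\beta_k}\,du=\pm\frac{1}{2\pi i}\big(u(c^+)-u(c^-)\big)\overline{\big(v(c^+)-v(c^-)\big)}\neq0 .$$
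This contradicts $v\circ\beta_k\in S^\perp$.
\end{Pf}

\noindent Irreducibility is lost when the coefficients are enlarged. The following weaker statement survives.

\begin{Prop}\label{lagrangian}
Let $M$ be a coefficient algebra. No unitary $U\in\Mat_d(M)$ has a $G$-invariant graph in $H_M$.
\end{Prop}

\begin{Pf}
Suppose that $U$ does. For $y\in T_g$ let $\Phi(y)$ be $\tr\log$ of the restriction to the graph of $U$ of the Hodge metric of $W=W(y)$. By (\ref{hodgemetric}) that restriction is $2(1-U^*W)(1-W^*W)^{-1}(1-W^*U)$, so
$$\Phi=\text{const}-\tr\log(1-W^*W)+2\,\mathrm{Re}\,\tr\log(1-U^*W).$$
A bounded change of basis in the graph alters $\Phi$ by a constant. Hence $d\Phi$ is $G$-invariant, and does not depend on the base-point $y_0$. A $K$-quasiconformal map distorts Dirichlet integrals by a factor at most $K$, so $\Phi$ is Lipschitz for the Teichm\"uller metric.

The last term in $\Phi$ is pluriharmonic. The Levi form of $\Phi$ at $y_0$, in the direction of a harmonic Beltrami differential $\mu$, is therefore $\tr\dot W^*\dot W$. By Rauch's formula \cite{NS}, $\dot W$ is multiplication by $\mu$ on holomorphic one-forms followed by projection to antiholomorphic ones. Writing the two projections in terms of the Bergman kernel gives
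$$\tr\dot W^*\dot W=\frac{1}{\pi^2}\int_{\Delta/\Gamma}\int_\Delta\frac{\mu(z)\overline{\mu(\zeta)}}{(1-z\bar\zeta)^4}.$$
By the reproducing formula for quadratic differentials, this is a universal positive multiple of the squared Weil-Petersson norm of $\mu$. Since $y_0$ was arbitrary, $dd^c\Phi$ is a non-zero constant multiple of $\omega_{WP}$.

Choose a smooth equivariant map $\tau:\dd\to T_g$ which, near each puncture of $B$, classifies a holomorphic family acquiring a node. The one-form $\tau^*d^c\Phi$ descends to $B$. It is bounded for the hyperbolic metric, since holomorphic discs in $T_g$ are Lipschitz for the Teichm\"uller metric. Stokes' theorem, applied along short horocycles, gives $\int_B\tau^*\omega_{WP}=0$. But by Wolpert's theorem \cite{Wo}, $\omega_{WP}$ extends over $\overline M_g$ to represent a positive multiple of $\kappa_1$. So this integral is a positive multiple of $\kappa(f)$, contradicting (\ref{lefschetz}).
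\end{Pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Descent}

The aim of this section is the following.

\begin{Thm}\label{descent}
For a Lefschetz fibration over $\sss^2$, every period map over any coefficient algebra is non-degenerate and takes values in $\Mat_d(N)$.
\end{Thm}

\noindent The argument is modelled on Clifford's theorem. The non-degenerate part of the period map is a variation of Hodge structure. After enlarging the coefficients we can move it around, and by (\ref{irreducible}) its translates span everything. Semisimplicity then shows that the whole module is a variation, and averaging identifies its polarisation with $\pm J$. We begin with the semisimplicity and the averaging. \medskip

A \emph{variation} over $M$ consists of a $G$-module $V=V^+\oplus V^-$, on which the form $J=\pm1$ is invariant, and a holomorphic family of contractions $Z_b:V^+\to V^-$ with equivariant graphs and $Z_0=0$. By the Schwarz lemma $\|Z_b\|\leq|b|$. Write $h_b$ for the Hodge metric (\ref{hodgemetric}) of $Z_b$, and $C_b=Jh_b$. Thus $h_0=1$, $\alpha h_b=h_{\alpha b}$, and $C_b$ is an involution whose $+1$-eigenspace is the graph of $Z_b$. Each $\alpha$ acts on $V$ with a bound depending only on the point $\alpha\cdot0\in\dd$. We also use the word variation for this structure transported by an isomorphism of $G$-modules.

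By (\ref{unitary}) we can fix a sequence $\alpha_k\in G$ with $\tr(1-W_k^*W_k)\to0$. Given a metric $h$ on a $G$-module, let $n_k(t)$ be the largest dimension of a submodule on which $\alpha_kh\leq th$. This is the spectral distribution function of $\alpha_kh$ relative to $h$. Call the module \emph{hyperbolic} if $n_k(t)-n_k(1/t)\to0$ for every $t>1$.

This notion does not depend on $h$. Given $h'$ and $\delta>0$, there is a constant $c$ with $c^{-1}h\leq h'\leq ch$ on a submodule of codimension at most $\delta$. Intersecting with that submodule and its image under $\alpha_k$ gives $n'_k(c^2t)\geq n_k(t)-2\delta$, and symmetrically. It follows that direct summands and finite direct sums of hyperbolic modules are hyperbolic. By (\ref{hodgemetric}), $H_M$ is hyperbolic.

The next Lemma adapts the semisimplicity theorems of Deligne and Corlette \cite{De,Co}.

\begin{Lem}\label{rigid}
Let $S$ be a $G$-submodule of a hyperbolic variation $V$. The orthogonal projection $P$ onto $S$ is $G$-equivariant and commutes with $J$ and with every $\hat Z_b$. Thus $V$ is the direct sum of the variations $S$ and $\ker P$. Every $G$-homomorphism between hyperbolic variations commutes with the operators $C_b$.
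\end{Lem}

\begin{Pf}
Let $\Phi(b)=\tr\log(h_b|_S)$. As in (\ref{lagrangian}), $d\Phi$ descends to $B$. Write $Z_b=b\theta+O(b^2)$, where $\|\theta\|\leq1$. Since $h_b=1-2\hat Z_b+2\hat Z_b^2+O(|b|^3)$,
$$\Phi(b)=-2\tr P\hat Z_b+2\tr P\hat Z_b^2-2\tr(P\hat Z_bP)^2+O(|b|^3).$$
The first term is harmonic, and we find
$$\frac{\partial^2\Phi}{\partial b\,\partial\bar b}(0)=2\tr P(\theta\theta^*+\theta^*\theta)-4\tr P\theta P\theta^*=2\|[P,\theta]\|_2^2 .$$
The same computation applies at any point of $\dd$, after moving that point to the origin and making a bounded change of basis (\ref{moebius}). So $\Phi$ is subharmonic and $d\Phi$ is bounded for the hyperbolic metric. By Stokes' theorem on $B$, $\Phi$ is harmonic. Therefore $P$ commutes with $\theta$ and $\theta^*$, and $h_b^{-1}dh_b$ preserves $S$ at the origin. This last statement is independent of the basis, so it holds at every point. Integrating from $h_0=1$, we see that $h_b$ preserves $S$, and so commutes with $P$. The $h_b$-orthogonal complement of $S$ is then independent of $b$, hence $G$-invariant.

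Now $P$ commutes with $\hat Z_b$, and $J$ anticommutes with $\hat Z_b$. So the off-diagonal part $\phi+\phi^*$ of $P$, where $\phi:V^+\to V^-$, also commutes with $\hat Z_b$. This gives $\phi^*Z_b=Z_b^*\phi$. One side is holomorphic, the other antiholomorphic, and both vanish at $0$, so $Z_b^*\phi=0$. Every $h_b$, and in particular every $\alpha_kh_0$, is then the identity on the image of $\phi$. Since $V$ is hyperbolic, $\phi=0$, and $P$ commutes with $J$. For the last assertion take $S$ to be the graph of the homomorphism.
\end{Pf}

\noindent Write $\ee$ for the trace-preserving conditional expectation from matrices over $M$ to matrices over $N$. We cannot apply $\ee$ to a metric, which need not be integrable. We use instead a barycentre of the kind introduced by Maronna and by Douady and Earle \cite{Mar,DE}.

\begin{Lem}\label{barycentre}
For each metric $h$ on $(\UU M)^n$ there is a unique metric $x=\bar h$ on $(\UU N)^n$ such that $\ee\big(x^{1/2}(x+h)^{-1}x^{1/2}\big)=\frac12$. Moreover $\overline{a^*ha}=a^*\bar ha$ for $a\in GL_n(\UU N)$, and $h\mapsto\bar h$ commutes with the automorphisms in $G$.
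\end{Lem}

\begin{Pf}
The equation is equivalent to $\ee(c(x+h)^{-1}c^*)=\frac12$ for any matrix $c$ over $\UU N$ with $x=c^*c$. So it has the stated symmetries. It is also preserved by $(x,h)\mapsto(x^{-1},h^{-1})$. We claim that if $x$ is a solution and $p=1_{(t,\infty)}(x)$, then
\begin{equation}\label{compare}
\tfrac12\tr p=\tr\big(p\,x^{1/2}(x+h)^{-1}x^{1/2}\big)\ \geq\ \tr\big(p\,t(t+h)^{-1}\big).
\end{equation}
Let $k\geq0$ be the Schur complement of $t(1-p)+h$ on the range of $p$. Then $p(t+h)^{-1}p=(tp+k)^{-1}$. Since $x\leq xp+t(1-p)$, we also have $p(x+h)^{-1}p\geq(xp+k)^{-1}$. For metrics $y$ on the range of $p$, the quantity
$$\tr y^{1/2}(y+k)^{-1}y^{1/2}=\tr p-\tr k^{1/2}(y+k)^{-1}k^{1/2}$$
increases with $y$. As $xp\geq tp$, this proves (\ref{compare}).

For uniqueness we may suppose that $1$ and $x$ are both solutions. Then $\frac12\tr p=\tr p(1+h)^{-1}$. For $t>1$ the operator $t(t+h)^{-1}-(1+h)^{-1}$ is positive and injective, so (\ref{compare}) forces $p=0$. Thus $x\leq1$, and likewise $x^{-1}\leq1$.

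For existence, first let $\epsilon\leq h\leq R$. The solutions are the fixed points of the map $x\mapsto2\,\ee\big((x^{-1}+h^{-1})^{-1}\big)$. This map is increasing in $x$ and in $h$, and preserves the interval $\epsilon\leq x\leq R$. Its iterates from $x=R$ decrease to a solution, which is increasing in $h$. In general, apply this to $\max(\epsilon,\min(h,R))$, let $R\uparrow\infty$, and then let $\epsilon\downarrow0$. By (\ref{compare}) any solution satisfies
$$\tr1_{(t,\infty)}(x)\leq2\tr h(t+h)^{-1},$$
and there is a similar bound for $x^{-1}$. So the solutions for the truncations, and their inverses, are bounded in measure. Both monotone limits therefore exist in measure and are metrics, and the equation passes to the limit.
\end{Pf}

\begin{Pf}[ of (\ref{descent})]
Let $Z$ be a period map over $M$, with graphs $E_b$. \medskip

\noindent\emph{Step 1: the non-degenerate part.} If $\|Z_bv\|=\|v\|$ for one $b$, then $Z_bv$ is constant, by the maximum principle in Hilbert space. So $Z_b$ is the orthogonal sum of a constant unitary, with graph $I$ say, and a contraction $Z'_b:K^+\to K^-$ for which $1-(\hat Z'_b)^2$ is injective. The submodule $I$ is the radical of $J$ on each $E_b$, so it is isotropic and $G$-invariant. Writing $\perp$ for the $J$-orthogonal complement, we obtain a $G$-module
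$$K=I^\perp/I\cong K^+\oplus K^-,$$
which is non-zero by (\ref{lagrangian}). The contractions $m_{-Z_0'}(Z'_b)$ vanish at $b=0$. They are the limits in measure, as $s\uparrow1$, of the holomorphic families of contractions $m_{-sZ'_0}(Z'_b)$, so they depend holomorphically on $b$. Thus the change of basis $m_{-Z_0'}$ exhibits $K$ as a variation. \medskip

\noindent\emph{Step 2: generic endomorphisms.} Let $F$ be the von Neumann algebra generated by free standard semicircular elements $s_1,s_2,\ldots$ \cite{VDN}. Form the amalgamated free product
$$M'=M*_N(N\,\bar\otimes\,F).$$
This is a coefficient algebra, with $G$ fixing each $s_k$. We extend $I$ and $K$ to $M'$ without changing notation. Since $s_k$ commutes with $N$, left multiplication by $s_k$ is a $G$-endomorphism of $H_{M'}$.

If $p,q$ are projections over the algebra generated by $M$ and the $s_i$ with $i\neq k$, freeness gives
\begin{equation}\label{free}
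\|qs_kp\|_2^2=\tr(q\,\ee p).
\end{equation}
For arbitrary projections over $M'$, approximation in $\|\cdot\|_2$ shows that (\ref{free}) holds in the limit $k\to\infty$. The support of $\ee p$ is the least projection over $N$ which dominates $p$. If $p$ projects onto a non-zero $G$-submodule, then the range of this support is $G$-invariant, and so is everything by (\ref{irreducible}). For such $p$,
\begin{equation}\label{full}
\tr(q\,\ee p)=0\quad\text{implies}\quad q=0.
\end{equation}

\noindent\emph{Step 3: $K$ is a direct summand of $H_{M'}$.} We show that the invariant form $Js_1$ is non-degenerate on $I$. The argument is a version of the one used in \cite{MSW} to exclude zero divisors, with a rotation in the style of Popa \cite{Pop} replacing a derivation. Let $p$ project onto $I$, and let $q\leq p$ project onto the radical of $Js_1$ on $I$. This radical is a $G$-submodule, and $pJs_1q=0=qJs_1p$. Rotating $(s_1,s_2)$ through an angle $t$ defines an automorphism $\sigma_t$ of $M'$ which fixes $M$, and $\sigma_t(q)\to q$ as $t\to0$. We have $\sigma_t(q)\leq p$ and
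$$pJ(s_1\cos t+s_2\sin t)\,\sigma_t(q)=0.$$
Multiplying on the left by $q$ gives $qJs_2\sigma_t(q)=0$ for small $t\neq0$, and hence $(JqJ)s_2q=0$. As $q$ does not involve $s_2$, (\ref{free}) and (\ref{full}) show that $q=0$.

It follows that $\{v\in I^\perp:pJs_1v=0\}$ is a $G$-invariant complement to $I$ in $I^\perp$, which we identify with $K$. The form $J$ is non-degenerate on it. So $K$ is a direct summand of the $G$-module $H_{M'}$, and in particular is hyperbolic. \medskip

\noindent\emph{Step 4: $H_{M'}$ is a variation.} By the limiting form of (\ref{free}) and by (\ref{full}), no non-zero projection annihilates all the submodules $s_kK$. So the dimensions of $S_k=s_1K+\cdots+s_kK$ increase to $2d$. Put $S_0=0$, and let $K_k\subset K$ be the complement, given by (\ref{rigid}), of $\{v\in K:s_kv\in S_{k-1}\}$. Each $K_k$ is a variation, $s_k$ is injective on it, and $S_k=S_{k-1}\oplus s_kK_k$.

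As a module, $K_k$ is unitarily equivalent to the orthogonal complement of $S_{k-1}$ in $S_k$. So the orthogonal sum of all the variations $K_k$ can be realised on $(\UU M')^{2d}$. It is a variation, because the bounds on $Z_b$ and on the action of $G$ are uniform in $k$. The maps $s_k|_{K_k}$ have a sum which converges in measure, since $\sum\dim K_k<\infty$. This sum is a surjective $G$-homomorphism to $H_{M'}$, and by dimension an isomorphism.

Thus $H_{M'}$ is a hyperbolic variation. Write $h_b$ and $C_b$ for its metrics and involutions. Its polarisation $h_bC_b$ is independent of $b$, but is not yet known to be related to $J$. By (\ref{rigid}) every $s_k$ commutes with $C_b$. If $p$ is the projection onto either eigenspace of $C_b$, then $(1-p)s_kp=0$ for all $k$. Letting $k\to\infty$ in (\ref{free}),
$$\|p-\ee p\|_2^2=\tr\big((1-p)\,\ee p\big)=0.$$
Hence $C_b$ is a matrix over $\UU N$. \medskip

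\noindent\emph{Step 5: the polarisation.} Let $x$ be a matrix over $\UU N$ which is self-adjoint for $h_0$. Its Cayley transform is a matrix over $\UU N$ which preserves $h_0$, so by (\ref{barycentre}) it preserves $\bar h_0$. Hence $x$ is self-adjoint for $\bar h_0$. Also, Borel functions of $x$ are limits in measure of polynomials in $x$, so they are again matrices over $\UU N$.

These remarks apply to $C_0$, and to the square root $a_b$ of the $h_0$-positive operator $C_0C_b=h_0^{-1}h_b$. Since $h_b=a_b^*h_0a_b$, we get
$$\bar h_b=a_b^*\bar h_0a_b=\bar h_0a_b^2=\bar h_0C_0C_b .$$
So $J'=\bar h_bC_b=\bar h_0C_0$ is a non-degenerate form over $\UU N$ which is independent of $b$. Both $\bar h_b$ and $C_b$ are equivariant, so $J'$ is $G$-invariant.

Now $J'^{-1}J$ is a $G$-endomorphism of $H_N$. It is self-adjoint for $J'$ and commutes with $C_0$ by (\ref{rigid}), so it is self-adjoint for $\bar h_0$. Its spectral projections are limits in measure of polynomials in it, and are therefore $G$-equivariant. By (\ref{irreducible}) it is a real scalar. Consequently $JC_0$ is a non-zero multiple of $\bar h_0$, and is definite.

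By (\ref{rigid}) the $G$-submodule $I$ is preserved by $C_0$. Since $I$ is isotropic for $J$, the definite form $JC_0$ vanishes on it. So $I=0$, and $Z$ is non-degenerate. By Step 1 the submodules $E_b$ now define a second structure of variation on $H_{M'}$. Applying (\ref{rigid}) to the identity map, $E_b$ is the $+1$-eigenspace of $C_b$. It is therefore defined over $N$, and so is $Z_b$.
\end{Pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Integrability}

It remains to produce a period map from finite covers. We use the elementary part of L\"uck's approximation argument \cite{Lu}.

\begin{Prop}\label{limit}
Let $G_n\subset G$ be normal subgroups of finite index such that the groups $\Gamma_n=G_n\cap\Gamma$ decrease to the trivial group. If the corresponding covers of $X^\circ$ are Hodge, there is a period map over some coefficient algebra.
\end{Prop}

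\begin{Pf}
The group $G$ acts on $H^1(\Gamma_n;\cc)$, and we are given a holomorphic family of polarised Hodge structures on this space, parametrised by $\dd$ and equivariant for $G_n$. We first make it equivariant for $G$. By \cite[1.12, 1.13]{De}, the variation is a sum of terms $S_i\otimes T_i$. Here the $S_i$ are distinct irreducible local systems, each with a complex variation of Hodge structure which is unique up to renumbering, and the $T_i$ are constant Hodge structures. If $S_i$ is not unitary then it has two Hodge types, so $T_i$ has only one, and the Hodge structure on $S_i\otimes T_i$ is determined by the local system. On the sum of the non-unitary terms the variation is therefore unique, and hence $G$-equivariant. The sum of the unitary terms is a complementary $G$-invariant subspace, real and symplectic. On it $G$ acts with compact closure, and so fixes a polarised Hodge structure, which we use in place of the given one. We now have $G$-equivariant holomorphic families of Hodge subspaces $E_b^n\subset H^1(\Gamma_n;\cc)$. In particular they are invariant under $\Gamma$.

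Let $M$ be a tracial ultraproduct of the algebras $M_n=\cc[\Gamma/\Gamma_n]$ along a non-principal ultrafilter. Since $\bigcap\Gamma_n=1$ it contains $N$, and it is a coefficient algebra. Triangulate $\Sigma$. A single complex of matrices over $\zz\Gamma$ computes $H^1(\Gamma_n;\cc)$ when read over $M_n$, and $H$ when read over $N$. Let $P_n$ and $P$ be the projections onto harmonic one-cochains. The ultralimit of the $P_n$ is annihilated by the Laplacian, so it is at most $P$. Its trace is $\lim b_1(\Gamma_n)/[\Gamma:\Gamma_n]=2d=\tr P$. So it equals $P$.

The Hermitian cup product $\Omega_n$ on harmonic cochains is the compression by $P_n$ of a fixed matrix over $\cc\Gamma$. So is its inverse, because Poincar\'e duality is a chain homotopy equivalence over $\zz\Gamma$. The action of $\alpha\in G$ is such a compression composed with the automorphism $\alpha$. All these operators are thus bounded uniformly in $n$, and their ultralimits are the corresponding operators for $H$. By continuous functional calculus, the same holds for $|\Omega_n|^{\pm1/2}$ and for the positive and negative spectral projections of $\Omega_n$.

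Write $E_b^n$ as the graph of an operator from the positive to the negative spectral subspace. This operator is a matrix over $M_n$, it is holomorphic in $b$, and it is a contraction for the metric $|\Omega_n|$. By Cauchy's estimates its ultralimit is a holomorphic family of contractions over $M$. Equivariance of the graphs is a polynomial identity among bounded operators, so it persists. Finally, the spectral splitting of $H$ differs from $H^+\oplus H^-$ by a bounded change of basis over $N$, which acts on contractions holomorphically by (\ref{moebius}). This gives the period map.
\end{Pf}

\begin{Pf}[ of Theorem (A)]
If $f$ is holomorphic over $j$, every finite cover of $X^\circ$ is a holomorphic family of curves, and so is Hodge.

For the converse, note that sequences $G_n$ as in (\ref{limit}) exist. Take characteristic subgroups $\Gamma_n\subset\Gamma$ of finite index decreasing to the trivial group. As $\pi_1(B)$ is free we have $G=\Gamma\rtimes\pi_1(B)$, and we can let $G_n$ be the normal core of $\Gamma_n\rtimes\pi_1(B)$.

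If the covers in any such sequence are Hodge, then (\ref{limit}), (\ref{descent}) and (\ref{schottky}) give an equivariant holomorphic map $\dd\to T_g$. So there is a holomorphic family of curves over $B$ with the monodromy of $f$. Its local monodromies are Dehn twists, so it extends over the punctures as a family of stable curves \cite{Im}. The monodromy of a stable degeneration whose nodes have equations $xy=t^{n_i}$ is the product of the $n_i$-th powers of the twists in their vanishing cycles. Each singular fibre therefore has one node, with $n_1=1$, and we have a holomorphic Lefschetz fibration.
\end{Pf}

\noindent Call a Lefschetz pencil \emph{compatible} with $\omega$ if it is pseudoholomorphic for an $\omega$-tame almost complex structure, its fibres are Poincar\'e dual to a positive multiple of $[\omega]$, and its blow-up is a Lefschetz fibration in our sense. The model is a pencil of high degree given by Donaldson's theorem \cite{Don}. Every component of every fibre of a compatible pencil contains a base-point.

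\begin{Pf}[ of Theorem (B)]
If $\omega$ is K\"ahler, the Kodaira embedding theorem gives a compatible holomorphic pencil, and (A) applies.

Conversely, suppose that the blow-up $X$ of a compatible pencil satisfies the condition. By (A) it carries an integrable structure $\mathcal J_1$ making the fibration holomorphic, and we can choose the identification to match the local models at the critical points. Let $\mathcal J_0$ be an almost complex structure, standard near those points, for which the fibration and the exceptional sections are pseudoholomorphic. Join the two by a path $\mathcal J_t$, fixed near the critical points, along which the fibration remains pseudoholomorphic. The Thurston-Gompf construction \cite{Go} provides a path of taming symplectic forms.

No non-constant $\mathcal J_t$-holomorphic sphere lies in a fibre. So sections cannot bubble, and the space of pseudoholomorphic sections in a given class is compact. Sections of square $-1$ are regular \cite{HLS} and unique in their classes. The exceptional sections therefore deform to $\mathcal J_1$-holomorphic sections, and they stay disjoint by positivity of intersections. Contracting them gives a projective surface with a holomorphic pencil isomorphic to the given one. Every fibre component contains a base-point, so the fibre class is ample by Nakai's criterion. A pencil determines the taming symplectic form in the class of its fibre up to isotopy \cite[Theorem 2.11]{Go}. Hence a multiple of $\omega$ is symplectomorphic to a K\"ahler form.
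\end{Pf}

\noindent We used that the base is a sphere only through (\ref{lefschetz}). Over any closed Riemann surface, the same proof shows that a Lefschetz fibration with at least one singular fibre is holomorphic provided that its monodromy is irreducible, the square of its relative canonical class is non-zero, and all its finite covers are Hodge. The first two conditions are also necessary \cite{Sh,Ar}.

Three points remain open. For bundles with no singular fibres, such as Kodaira fibrations, we have proved only (C); the proof of (\ref{irreducible}) needs a Dehn twist. In (A) one complex structure $j$ must serve for all the covers, and we do not know whether it may be allowed to vary with the cover. Finally, the argument gives no bound on the degree of the first cover which exposes a non-holomorphic fibration.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
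\begin{small}
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{Ar} S.~Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Math. USSR Izv. \textbf{5} (1971).
\bibitem{BS} I.~Banerjee and N.~Salter, \emph{Monodromy and vanishing cycles for sufficiently ample linear systems on simply connected surfaces}, arXiv:2512.04018.
\bibitem{Bo} F.~Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. \textbf{124} (1986).
\bibitem{BBCM} J.~Brock, K.~Bromberg, R.~Canary and Y.~Minsky, \emph{Convergence properties of end invariants}, Geom. Topol. \textbf{17} (2013).
\bibitem{Ca} R.~Canary, \emph{Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{6} (1993).
\bibitem{Co} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988).
\bibitem{De} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. \textbf{67}, Birkh\"auser, 1987.
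\bibitem{Do} J.~Dodziuk, \emph{De Rham-Hodge theory for $L^2$-cohomology of infinite coverings}, Topology \textbf{16} (1977).
\bibitem{Don} S.~Donaldson, \emph{Lefschetz pencils on symplectic manifolds}, J. Differential Geom. \textbf{53} (1999).
\bibitem{DE} A.~Douady and C.~Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. \textbf{157} (1986).
\bibitem{FK} T.~Fack and H.~Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986).
\bibitem{Fu} H.~Furstenberg, \emph{Random walks and discrete subgroups of Lie groups}, in Advances in probability and related topics \textbf{1}, Dekker, 1971.
\bibitem{Go} R.~Gompf, \emph{Toward a topological characterization of symplectic manifolds}, J. Symplectic Geom. \textbf{2} (2004).
\bibitem{GS} R.~Gompf and A.~Stipsicz, \emph{4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.
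\bibitem{HLS} H.~Hofer, V.~Lizan and J.-C.~Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. \textbf{7} (1997).
\bibitem{Im} Y.~Imayoshi, \emph{Holomorphic families of Riemann surfaces and Teichm\"uller spaces}, in Riemann surfaces and related topics, Ann. of Math. Stud. \textbf{97}, 1981.
\bibitem{IS} Y.~Imayoshi and H.~Shiga, \emph{A finiteness theorem for holomorphic families of Riemann surfaces}, in Holomorphic functions and moduli II, Springer, 1988.
\bibitem{Iv} N.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc., 1992.
\bibitem{Ko} T.~Koberda, \emph{Asymptotic linearity of the mapping class group and a homological version of the Nielsen-Thurston classification}, Geom. Dedicata \textbf{156} (2012).
\bibitem{Lu} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
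\bibitem{LS} T.~Lyons and D.~Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. \textbf{19} (1984).
\bibitem{MT} J.~Maher and G.~Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. \textbf{742} (2018).
\bibitem{MSW} T.~Mai, R.~Speicher and M.~Weber, \emph{Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension}, Adv. Math. \textbf{304} (2017).
\bibitem{Mar} R.~Maronna, \emph{Robust $M$-estimators of multivariate location and scatter}, Ann. Statist. \textbf{4} (1976).
\bibitem{Ma} B.~Maskit, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups II}, Ann. of Math. \textbf{91} (1970).
\bibitem{McM} C.~McMullen, \emph{Entropy on Riemann surfaces and the Jacobians of finite covers}, Comment. Math. Helv. \textbf{88} (2013).
\bibitem{Mo} N.~Monden, \emph{Lefschetz fibrations with small slope}, Pacific J. Math. \textbf{267} (2014).
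\bibitem{NS} S.~Nag and D.~Sullivan, \emph{Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}, Osaka J. Math. \textbf{32} (1995).
\bibitem{OS} B.~Ozbagci and A.~Stipsicz, \emph{Noncomplex smooth 4-manifolds with genus-2 Lefschetz fibrations}, Proc. Amer. Math. Soc. \textbf{128} (2000).
\bibitem{Po} C.~Pommerenke, \emph{Univalent functions}, Vandenhoeck \& Ruprecht, 1975.
\bibitem{Pop} S.~Popa, \emph{Deformation and rigidity for group actions and von Neumann algebras}, Proc. ICM Madrid 2006, Vol.~I.
\bibitem{Sh} H.~Shiga, \emph{On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. \textbf{122} (1997).
\bibitem{ST} B.~Siebert and G.~Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. \textbf{161} (2005).
\bibitem{Sm2} I.~Smith, \emph{Geometric monodromy and the hyperbolic disc}, Q. J. Math. \textbf{52} (2001).
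\bibitem{Sm} I.~Smith, \emph{Symplectic four-manifolds and conformal blocks}, arXiv:math/0302088.
\bibitem{St} A.~Stipsicz, \emph{On the number of vanishing cycles in Lefschetz fibrations}, Math. Res. Lett. \textbf{6} (1999).
\bibitem{TT} L.~Takhtajan and L.-P.~Teo, \emph{Weil-Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. \textbf{183} (2006).
\bibitem{VDN} D.~Voiculescu, K.~Dykema and A.~Nica, \emph{Free random variables}, Amer. Math. Soc., 1992.
\bibitem{Wa} Q.~Wang, \emph{A note on Hodge theoretic anabelian geometry}, arXiv:2603.05968.
\bibitem{Wo} S.~Wolpert, \emph{On the homology of the moduli space of stable curves}, Ann. of Math. \textbf{118} (1983); \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. \textbf{31} (1990).
\bibitem{Xu} S.~S.~Xu, \emph{Section conjectures over $\mathbb{C}$ and Kodaira fibrations}, arXiv:2407.03248.

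\end{thebibliography}
\end{small}

\end{document}
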